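\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\overline{\mathbb{P}}}
\newcommand{\Eb}{\overline{\mathbb{E}}}
\newcommand{\PPo}{\mathbf{P}^\omega}
\newcommand{\EEo}{\mathbf{E}^\omega}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\med}{med}

\title[The exact speed of the CLT among i.i.d.\ conductances]{The exact speed of the central limit theorem for the random walk among arbitrary i.i.d.\ conductances}
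\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the variable speed random walk on $\Z^d$, $d\ge2$, among i.i.d.\ conductances with values in $[0,\infty)$. The only assumption is that the positive conductances percolate. We prove that the Kolmogorov distance between a rescaled coordinate of the walk and its Gaussian limit is of order exactly $t^{-1/2}+h(t)$, where $h$ is an explicit function of the law of the conductances near $0$. This holds under the averaged measure for $d\ge2$, and in almost every environment for $d\ge3$. We also identify the leading correction caused by traps, and show that for $d\ge3$ the corrector is always stationary, with moments of every order.
\end{abstract}
\maketitle

\section{Introduction}

A random walk among random conductances looks like a Brownian motion on large scales. Under the measure averaged over the environment, this goes back to \cite{kv}. For i.i.d.\ conductances, the qualitative theory is complete. After \cite{bp,mat} and several other works, it was shown in \cite{abdh} that the variable speed walk satisfies an almost sure invariance principle as soon as the positive conductances percolate. No moment condition is needed, although small conductances create traps that can destroy the Gaussian behaviour of return probabilities \cite{fm,bbhk}.

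The speed of this convergence was first studied by Mourrat \cite{mo12}. For uniformly elliptic conductances, he proved an averaged Berry--Esseen estimate with speed $t^{-1/10}$ for $d\le2$ and $t^{-1/5}$ for $d\ge3$, up to logarithms, and pointed out that these exponents should not be optimal. He obtained sharper rates for smooth test functions in \cite{mo14}. Andres and Neukamm \cite{an} reached the exponent $1/5$ for $d=2$, up to a logarithm. They also allowed correlated and degenerate conductances with sufficiently many positive and negative moments. In that setting they obtained the speeds $t^{-1/10+\eps}$ for $d=3$ and $t^{-1/5+\eps}$ for $d\ge4$, and a time-integrated almost sure estimate. They expected the true speed to depend on the degeneracy.

On the analytic side, the quantitative theory of \cite{go,gno,akm} was extended to percolation clusters in \cite{ad,da}. Dario and Gu \cite{dg} deduced an almost sure local limit theorem with speed $t^{-1/2+\eps}$ for conductances in $\{0\}\cup[c,1]$; see \cite[Theorem~9.11]{akm} for uniformly elliptic diffusions. For degenerate conductances, Gloria and Qi \cite{gq} recently proved sharp growth bounds on correctors, again under high positive and negative moments. To our knowledge, the speed of the central limit theorem has not been determined in the generality of \cite{abdh}, and the almost sure speed $t^{-1/2}$ was not known even for uniformly elliptic conductances.

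In this article we determine the speed, up to constants, for every i.i.d.\ law covered by \cite{abdh}. It is the sum of the lattice effect $t^{-1/2}$ and of the average fraction of the time interval $[0,t]$ that the walk needs to leave the trap in which it starts.

\section{Notations and results}

Let $d\ge2$, and let $\omega=(\omega_e)$ be i.i.d.\ random variables with values in $[0,\infty)$, indexed by the nearest-neighbour edges of $\Z^d$. Their law is $\P$, and $(\tau_x)$ are the translations of the environment. An edge is \emph{open} if $\omega_e>0$. Our only assumption is
\begin{itemize}
\item[(H)] $\P[\omega_e>0]>p_c$, the threshold of bond percolation on $\Z^d$.
\end{itemize}
Let $\cC$ be the infinite open cluster. The walk $(X_t)$ has generator
$$
Lf(x)=\sum_{y\sim x}\omega_{xy}(f(y)-f(x)),
$$
and law $\PPo_x$ when started from $x$. The averaged measure is $\Pb=\P[\,\cdot\mid 0\in\cC]\,\PPo_0$. In the theorems below, ``almost every $\omega$'' refers to $\P[\,\cdot\mid0\in\cC]$. By \cite[Theorem~1.1]{abdh}, for almost every $\omega$ the walk does not explode, and its diffusive rescaling converges to a Brownian motion with covariance $\sigma^2\,\mathrm{Id}$, where $\sigma>0$ is deterministic.

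Fix a unit vector $\xi\in\R^d$. Let $\Phi$ be the standard normal distribution function, and set
$$
\Delta(t)=\sup_{x\in\R}\big|\Pb[\xi\cdot X_t\le\sigma x\sqrt t]-\Phi(x)\big|,\qquad
\Delta^\omega(t)=\sup_{x\in\R}\big|\PPo_0[\xi\cdot X_t\le\sigma x\sqrt t]-\Phi(x)\big|.
$$
Let $k=2d$ if $\P[\omega_e=0]=0$, and $k=1$ otherwise. This is the number of small open conductances needed to build a trap. For $t\ge1$, define
\begin{equation}\label{defh}
h(t)=\frac1t\Big(1+\int_0^t\P[0<\omega_e<1/s]^k\dd s\Big).
\end{equation}
The function $h$ decreases to $0$, the function $t\,h(t)$ is non-decreasing, and $1/t\le h(t)\le2$.

\begin{thm}\label{main}
Assume \textup{(H)}. The following estimates hold for all $t\ge1$.
\begin{itemize}
\item[(i)] $\Delta(t)\le C\,(t^{-1/2}+h(t))$.
\item[(ii)] If $d\ge3$, then $\Delta^\omega(t)\le C(\omega)\,t^{-1/2}+C\,h(t)$ for almost every $\omega$. If $d=2$, the same holds with $t^{-1/2+\eps}$ in place of $t^{-1/2}$, for any $\eps>0$.
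\item[(iii)] Suppose that $\xi$ is proportional to a vector of $\Z^d$. Then $\Delta(t)\ge c\,(t^{-1/2}+h(t))$ with $c>0$. If $d\ge3$, then also $\Delta^\omega(t)\ge c(\omega)(t^{-1/2}+h(t))$ with $c(\omega)>0$, for almost every $\omega$.
\end{itemize}
\end{thm}

In lattice directions, the classical speed $t^{-1/2}$ thus holds if and only if $\P[0<\omega_e<u]=O(u^{1/(2k)})$ as $u\to0$. This covers uniformly elliptic conductances and supercritical percolation clusters. If $\P[\omega_e<u]\asymp u^\beta$, the speed is $t^{-\min(1/2,\,2d\beta)}$, with a transition at $\beta=1/(4d)$. The upper tail of the conductances plays no role.

Theorem~\ref{main} follows from an expansion of Edgeworth type. Let $K$ be a large constant, fixed in Section~\ref{s:geom}. A site is \emph{regular} if all adjacent conductances lie in $\{0\}\cup[1/K,K]$. The \emph{backbone} $\cB\subset\cC$ is the set of sites that lie on an infinite self-avoiding open path of regular sites. Let $T=\inf\{t\ge0:X_t\in\cB\}$. For $s>0$ and $y=x/(\sigma\sqrt s)$, put
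$$
\Gamma_s(x)=\Phi(y),\qquad\Lambda_s(x)=-s\,\partial_s\Gamma_s(x)=\tfrac12\,y\,\Phi'(y),
$$
and put $\Gamma_s=\Lambda_s=0$ for $s\le0$. Define the deterministic functions
$$
A_t=\Eb[\Gamma_{t-T}]+\Eb[\Lambda_{t-T}]-\Lambda_t,\qquad Q_t=\Gamma_t+\Eb[\Lambda_{t-T}]-\Lambda_t .
$$

\begin{thm}\label{edge}
Assume \textup{(H)}. For $t\ge1$,
$$
\sup_{x\in\R}\big|\Pb[\xi\cdot X_t\le x,\ T\le t]-A_t(x)\big|\le C\,(t^{-1/2}+h(t)^2).
$$
If $d\ge3$, then for almost every $\omega$ and all $t\ge1$,
$$
\sup_{x\in\R}\big|\PPo_0[\xi\cdot X_t\le x]-Q_t(x)\big|\le C(\omega)\,t^{-1/2}+C\,h(t)^2.
$$
If $d=2$, the last estimate holds with $t^{-1/2+\eps}$ in place of $t^{-1/2}$, for any $\eps>0$.
\end{thm}

The proof also gives the following result. It was known under uniform ellipticity \cite{go}, under moment conditions \cite{an,gq} (with finitely many moments), and in the form of bounds on increments for percolation \cite{da}.

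\begin{thm}\label{corr}
Assume \textup{(H)} and $d\ge3$. There is a random variable $\chi$, with moments of every order, such that $x\mapsto\xi\cdot x+\chi(\tau_x\omega)$ is almost surely harmonic on $\cC$.
\end{thm}

\noindent\textbf{Notations.} Constants $c,C$ may depend on $d$, $\xi$, $K$ and $\P$. We write $|x|$ for the supremum norm and $B_r(x)=\{y\in\Z^d:|y-x|<r\}$. We set $B_r=B_r(0)$, so that $B_1=\{0\}$. The Dirichlet form is $\cE(f)=\sum_e\omega_e|\nabla f(e)|^2$, and $\cE_V$ is the same sum restricted to the edges inside $V$. The norm of $L^p(\P)$ is $\|\cdot\|_p$. Random variables defined only on $\{0\in\cC\}$ are extended by $0$.

Most quantities depend on a scale $R\ge1$. Borrowing a notation from random matrix theory, we write $Y\prec M$, or $Y=O_\prec(M)$, if for all $p<\infty$ and $\eps>0$ one has $\|Y\|_p\le C_{p,\eps}R^\eps M$, uniformly in $R$ and in the other parameters. Here $M$ is deterministic. This relation is stable under products, and under maxima over $R^C$ random variables. An event is \emph{overwhelming} if its complement has probability $O(R^{-n})$ for every $n$. When $Y\prec R^C$ and $M\ge R^{-C}$, it suffices to prove $Y\prec M$ on an overwhelming event. We use these facts without further mention.

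\section{Structure of the proof}\label{s:structure}

Let $\varphi_t^\omega$ be the characteristic function of $\xi\cdot X_t$ under $\PPo_0$. Reversibility and stationarity give
$$
\Eb[\varphi^\omega_{2t}]=\big|\Eb[\varphi^\omega_t]\big|^2+\mathrm{Var}[\varphi_t^\omega].
$$
If the variance is small, the law at time $2t$ is almost the convolution square of the law at time $t$, and this forces it to be almost Gaussian. The error is \emph{quadratic} in the fluctuations of $\varphi_t^\omega$. Hence a concentration estimate that loses a factor $t^\eps$ still gives a sharp result, and such an estimate can be proved with no ellipticity. We carry out this plan for Laplace transforms in time, where traps enter through a single scalar function.

Let $\Sigma=\{\lambda\ne0:|\arg\lambda|\le3\pi/4\}$. For $\lambda\in\Sigma$ and $\theta\in[-1,1]$, we always write
$$
R=\max(1,|\lambda|^{-1/2}),\qquad e_\theta(x)=e^{i\theta\,\xi\cdot x},\qquad\gamma(R)=R\sqrt{h(R^2)}.
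$$
Note that $1\le\gamma(R)\le2R$, that $\gamma$ is non-decreasing, and that $\gamma(R)/R$ is non-increasing. For $\lambda>0$, define
$$
U(x)=U_{\lambda,\theta}(x)=\int_0^\infty e^{-\lambda t}\,\EEo_x[e_\theta(X_t)]\dd t,\qquad g(\lambda,\theta)=\Eb[U(X_T)],
$$
$$
m(\lambda)=\Eb[e^{-\lambda T}],\qquad W(\lambda,\theta)=\Eb[e^{-\lambda T}U(X_T)]=\int_0^\infty e^{-\lambda t}\,\Eb[e_\theta(X_t);T\le t]\dd t .
$$
We will see after Lemma~\ref{apriori} that these functions extend analytically to $\Sigma$, that $U(0)$ and $W$ are $O(1/|\lambda|)$ at infinity, and that
\begin{equation}\label{crude}
\Eb\big|U(0)-1/\lambda\big|+\big|W-m/\lambda\big|\le C|\theta|R^{d+3}.
\end{equation}
The three main steps are the following.

\begin{prop}\label{traps}
For $t\ge1$, one has $c\,h(t)\le t^{-1}+\Eb[1\wedge(T/t)]\le C\,h(t)$. The law of $T$ under $\Pb$ has a non-increasing density on $(0,\infty)$. For $\lambda\in\Sigma$, one has $|1-m(\lambda)|\le C\,h(R^2)$.
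\end{prop}

\begin{prop}\label{mean}
Let $a=\sigma^2\theta^2/2$ and $g^*=m/(\lambda m+a)$. For every $\eps>0$ there are $\theta_0>0$ and $C$ such that, for $|\theta|\le\theta_0$ and $R\ge1/\theta_0$,
$$
|g-g^*|+|W-m\,g^*|\le C\,R^\eps\gamma(R).
$$
\end{prop}

Since $m(\lambda)\to1$ as $\lambda\to0$ in $\Sigma$, we have, for $R$ large,
\begin{equation}\label{gstar}
|\lambda m+a|\asymp|\lambda|+\theta^2,\qquad|g^*|\asymp(|\lambda|+\theta^2)^{-1}.
\end{equation}

\begin{prop}\label{fluct}
Let $d\ge3$. There are $\delta,\theta_0>0$ and a random variable $\chi$ with moments of every order such that, for $|\theta|\le\theta_0$ and $R\ge1/\theta_0$, on the event $\{0\in\cC\}$,
$$
U(0)=g+i\theta g^*\chi+(1+\EEo_0[T])\,O_\prec(R^{1-\delta}).
$$
For $d=2$, this holds with $\chi=0$ and $\delta=0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{edge}]
Taking the Fourier--Stieltjes transform in $x$ and then the Laplace transform in $t$ sends $A_t$ and $Q_t$ to
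$$
\hat A=\frac m{\lambda+a}-\frac{(1-m)a}{(\lambda+a)^2},\qquad\hat Q=\frac1{\lambda+a}-\frac{(1-m)a}{(\lambda+a)^2}.
$$
Expand $g^*=(\lambda+a/m)^{-1}$ in powers of $1-m$. By Proposition~\ref{traps}, for $R$ large,
\begin{equation}\label{taylor}
|m\,g^*-\hat A|+|g^*-\hat Q|\le C\,h(R^2)^2\,\frac a{(|\lambda|+a)^2}.
\end{equation}
Choose $\theta_0$ small enough for \eqref{gstar}, \eqref{taylor}, Proposition~\ref{fluct}, and Proposition~\ref{mean} with $\eps=1/5$. Let $D=W-\hat A$ in the averaged case and $D=U(0)-\hat Q$ in the almost sure case, and set
$$
J(\lambda)=\int_{-\theta_0}^{\theta_0}|D(\lambda,\theta)|\,\frac{\mathrm d\theta}{|\theta|}.
$$

The density of $T$ at $s$ is at most $1/s$, so $\Eb[(t-T)^{-1/2};T<t]\le Ct^{-1/2}$. Hence $A_t$ and $Q_t$ are $Ct^{-1/2}$-Lipschitz. Esseen's smoothing inequality \cite[Chapter~V]{pet} states that if $F$ is bounded and non-decreasing, $F_1$ has bounded variation, and $F(-\infty)=F_1(-\infty)$, then
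$$
\sup|F-F_1|\le C\int_{-\theta_0}^{\theta_0}\big|\widehat{\mathrm dF}-\widehat{\mathrm dF_1}\big|\,\frac{\mathrm d\theta}{|\theta|}+\frac{C\,\mathrm{Lip}(F_1)}{\theta_0}.
$$
Let $n$ be a power of $2$ and $t\in[n,2n]$. We invert the Laplace transform along the boundary $\mathcal K_n$ of $\Sigma\setminus\{|\lambda|<1/n\}$, on which $|e^{\lambda t}|\le Ce^{-cn|\lambda|}$. Each supremum in the theorem is then at most
\begin{equation}\label{contour}
Cn^{-1/2}+C\int_{\mathcal K_n}e^{-cn|\lambda|}J(\lambda)\,|\mathrm d\lambda|.
\end{equation}

By \eqref{crude}, $\Eb|D|\le C|\theta|R^{d+3}$. So the range $|\theta|\le R^{-d-3}$ contributes $O(1)$ to $\Eb[J]$, and so does the whole range if $R<1/\theta_0$. The remaining range has mass $O(\log R)$ for $\mathrm d\theta/|\theta|$, and
$$
R^{1/5}\gamma(R)\log R\le CR^{5/4}h(R^2)^{1/2}\le C\big(R+R^2h(R^2)^2\big).
$$
The right side of \eqref{taylor} integrates to at most $CR^2h(R^2)^2$. In the averaged case, we thus get $J\le C(R+R^2h(R^2)^2)$. On $\mathcal K_n$ we have $R^2\le n$, and therefore $R^2h(R^2)^2\le n^2h(n)^2|\lambda|$. So \eqref{contour} is at most $C(n^{-1/2}+h(n)^2)$, as claimed.

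In the almost sure case, we also use Proposition~\ref{fluct} and $\int|g^*|\dd\theta\le CR$. This adds to the bound on $J$ the terms
$$
C|\chi|R+(1+\EEo_0[T])\,Y_\lambda,\qquad\text{where }\ \Eb[Y_\lambda]\le C_\eps R^{1-\delta+\eps}.
$$
The first term contributes $C|\chi|n^{-1/2}$ to \eqref{contour}. The variable $Y^{(n)}=\int_{\mathcal K_n}e^{-cn|\lambda|}Y_\lambda|\mathrm d\lambda|$ has mean $O(n^{(-1-\delta+\eps)/2})$. Summing over the powers of $2$, we find that $\sum_n n^{1/2}Y^{(n)}$ is almost surely finite if $d\ge3$, and that $\sum_nn^{1/2-\eps}Y^{(n)}$ is if $d=2$. Finally, $\EEo_0[T]<\infty$ almost surely, by Lemma~\ref{geom} below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $u\ge0$ we have $|\Gamma_t-\Gamma_{t-u}|+|\Lambda_t-\Lambda_{t-u}|\le C(1\wedge(u/t))$, uniformly in $x$. Parts (i) and (ii) follow from this, Theorem~\ref{edge} and Proposition~\ref{traps}.

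For (iii), take $x=-2\sigma\sqrt t$. For $u\in(0,1]$ and $y=2/\sqrt u$, let
$$
f_1(u)=\tfrac12y\Phi'(y),\qquad f_2(u)=\tfrac12y\Phi'(y)-\Phi(-y),
$$
and let $f_1=f_2=0$ on $(-\infty,0]$. The derivatives in $y$ are $\frac12(1-y^2)\Phi'(y)$ and $\frac12(3-y^2)\Phi'(y)$, which are negative for $y\ge2$. Hence $f_j(1)-f_j(1-v)\ge c(1\wedge v)$ for $v\ge0$. Now
$$
Q_t(x)-\Gamma_t(x)=\Eb[f_1(1)-f_1(1-T/t)],\qquad A_t(x)-\Gamma_t(x)=\Eb[f_2(1)-f_2(1-T/t)].
$$
Since $\Pb[\xi\cdot X_t\le x]\ge\Pb[\xi\cdot X_t\le x,\,T\le t]$ and $h(t)\to0$, we obtain $\Delta(t)\ge c\,h(t)-Ct^{-1/2}$. For $d\ge3$, we likewise obtain $\Delta^\omega(t)\ge c\,h(t)-C(\omega)t^{-1/2}$. On the other hand, the distribution function of $\xi\cdot X_t$ is constant on a fixed interval $[0,c)$, so $\Delta(t)$ and $\Delta^\omega(t)$ are at least $ct^{-1/2}$. A convex combination of the two bounds gives (iii).
\end{proof}

\subsection*{Organization of the paper}
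Section~\ref{s:geom} describes the backbone and proves Proposition~\ref{traps}. The use of such a backbone comes from \cite{bp,mat,abdh}. Section~\ref{s:conc} shows that $U$ is concentrated on $\cB$. It follows the principle of Gloria and Otto \cite{go} of combining a concentration inequality with elliptic regularity, in a self-improving form related to that of \cite{gq}. The study of the resolvent applied to plane waves goes back to \cite{cn}. Proposition~\ref{mean} is proved in Section~\ref{s:mean}. The formula for $g^*$ is of the kind found in double porosity models \cite{adh}. Section~\ref{s:corr} proves Proposition~\ref{fluct} and Theorem~\ref{corr}. Appendix~\ref{s:osc} contains the regularity estimate that we need.

\subsection*{On the optimality of Theorem~\ref{main}}
One case is not settled up to constants: the almost sure estimate for $d=2$, where we lose a factor $t^\eps$ on the term $t^{-1/2}$. We expect a logarithmic correction to be really present there, because the corrector is not stationary. We make no claim about the constant speed walk, for which large conductances are traps as well.

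\section{The backbone and its holes}\label{s:geom}

A \emph{hole} is a connected component of $\Z^d\setminus\cB$ for the open edges. Let $[x]$ be the point of $\cB$ closest to $x$, with ties broken by the lexicographic order, and write $\tilde f(x)=f([x])$. Let $N(x)$ be the smallest integer $n\ge2$ such that:
\begin{itemize}
\item[(a)] $\cB$ meets $B_n(x)$;
\item[(b)] every hole that meets $B_2(x)$ is contained in $B_n(x)$;
\item[(c)] any two points of $\cB\cap B_{2n}(x)$ are joined by an open path in $\cB\cap B_{4n}(x)$.
\end{itemize}

\begin{lem}\label{geom}
If $K$ is large enough, then $\P[N(0)>n]\le Ce^{-cn}$.
\end{lem}

\begin{proof}
This is the usual block argument, as in \cite{ap}. Call $z\in\Z^d$ good if three conditions hold in the cube $lz+[-l,l]^d$: all its sites are regular; it contains an open cluster joining each pair of opposite faces; and every open path in it of diameter at least $l/4$ belongs to that cluster. By \cite{pp} (see also \cite[Section~7.4]{gri}), the probability of being good is as close to $1$ as we wish if $l$, and then $K$, are large. By \cite{lss}, the good sites dominate a Bernoulli site percolation of parameter close to $1$. Let $\mathbf C$ be the infinite cluster of the latter. By the Peierls argument, the diameters of the $*$-connected components of $\Z^d\setminus\mathbf C$ have exponential tails. The outer $*$-boundary of each component is a connected subset of $\mathbf C$ \cite{tim}.

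The crossing clusters of neighbouring good cubes intersect, so those indexed by $\mathbf C$ lie in $\cB$. Outside an event of probability $Ce^{-cn}$, all components of $\Z^d\setminus\mathbf C$ that meet $B_{4n/l}$ have diameter at most $n/(100l)$. For $n$ large, (a) then holds. Moreover, an open path started in $B_{2n}$ meets a crossing cluster indexed by $\mathbf C$ before it has moved a distance $n/2$. This gives (b). It also gives (c), because two such clusters can be joined by following a shortest path of cubes and going around the components of $\Z^d\setminus\mathbf C$ along their boundaries.
\end{proof}

We fix $K\ge1$ such that Lemma~\ref{geom} holds and $\P[\omega_e>K]\le(8d)^{-2}$. If $y\sim x$, then $[x]$ and $[y]$ lie in $B_{2N(x)}(x)$. By (c) and the Cauchy--Schwarz inequality,
\begin{equation}\label{ext}
|\tilde f(x)-\tilde f(y)|^2\le CN(x)^d\sum_{e\subset B_{4N(x)}(x)}(\omega_e\wedge1)\,|\nabla f(e)|^2 .
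\end{equation}

Let $\cB^+$ consist of $\cB$ and of the sites joined to $\cB$ by an open edge.

\begin{lem}\label{holder}
There is $\alpha\in(0,1)$ with the following property. Fix $\eps>0$, and let $R^\eps\le r\le\rho\le R$. On an overwhelming event, every $w:\Z^d\to\mathbb C$ satisfies
$$
\osc_{\cB^+\cap B_r}w\le C\Big(\frac r\rho\Big)^\alpha\max_{\cB\cap B_{2\rho}}|w|+C\rho^{2d}\max_{B_{2\rho}}|Lw| .
$$
\end{lem}

\begin{proof}
Let $V$ be the union of $\cC\cap B_\rho$ and of the holes in $\cC$ that meet $B_{\rho+1}$. On an overwhelming event, $V\subset B_{2\rho}$ and every open edge leaving $V$ ends in $\cB\cap B_{2\rho}$. Let $G_V$ be the Green function of the walk killed outside $V$. Then $w=w_0-G_VLw$ on $V$, where $w_0$ is harmonic in $V$ and bounded by $\max_{\cB\cap B_{2\rho}}|w|$. Applying Lemma~\ref{osc} to $w_0$ at the scales $r,5r,25r,\dots$ gives the first term.

A point $x\in\cB^+\cap V$ is joined to $V^c$ by at most $|V|$ edges of conductance at least $1/K$. Since $G_V(x,x)$ is the effective resistance from $x$ to $V^c$, we get $G_V(x,y)\le G_V(x,x)\le K|V|$. This gives the second term.
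\end{proof}

Let $G^\circ_\lambda$ be the resolvent of the walk killed on $\cB$. It is a finite symmetric matrix on each hole, and it vanishes on $\cB$. For $z\in\cB$, put
$$
P_\lambda(x,z)=\1_{x=z}+\sum_yG^\circ_\lambda(x,y)\,\omega_{yz}.
$$
These kernels are defined for $\lambda\in\Sigma$, and on $\cC$ also for $\lambda=0$. For $\lambda\ge0$ and $x\in\cC$, we have $P_\lambda f(x)=\EEo_x[e^{-\lambda T}f(X_T)]$. The resolvent identity gives
\begin{equation}\label{resP}
P_{\lambda'}-P_\lambda=(\lambda-\lambda')\,G^\circ_\lambda P_{\lambda'}.
\end{equation}
On $\{0\in\cC\}$, let $\eta_\lambda=\sum_z|P_\lambda(0,z)-P_0(0,z)|$. We prove Proposition~\ref{traps} together with the bounds
\begin{equation}\label{eta}
\eta_\lambda\le CN(0)^{4d},\qquad\Eb[\eta_\lambda]\le C\,h(R^2)\qquad(\lambda\in\Sigma).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{traps} and of \eqref{eta}]
If $0\in\cB$, then $T=\eta_\lambda=0$. Otherwise, let $H\subset\cC$ be the hole of $0$. Let $w>0$ be the largest number such that every point of $H$ is joined to $\cB$ by edges of conductance at least $w$. The resistance bound used above gives $\EEo_y[T]\le|H|^2/w$ for $y\in H$.

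By \eqref{resP}, $P_0-P_\lambda=\lambda G_\lambda^\circ P_0$. We have $|\lambda+u|\ge c(|\lambda|+u)$ for $u\ge0$, and $0\le P_0\le1$. The spectral theorem in $\ell^2(H)$ therefore yields
$$
|P_\lambda(0,z)-P_0(0,z)|\le C\big\||\lambda|G^\circ_{|\lambda|}P_0(\cdot,z)\big\|_{\ell^2(H)}\le C\sum_{y\in H}\EEo_y[1-e^{-|\lambda|T}].
$$
Thus $\eta_\lambda$ and $\EEo_0[1\wedge(T/t)]$, with $t=R^2$, are both at most
\begin{equation}\label{bottle}
CN(0)^{4d}\,\Big(1\wedge\frac1{tw}\Big)=\frac{CN(0)^{4d}}t\int_0^t\1_{\{w<1/s\}}\dd s .
\end{equation}

Let $s>K$. If $w<1/s$, there is a non-empty subset of $H$ whose boundary edges all have conductance less than $1/s$. It has at least $2d$ boundary edges, and at least one is open. So at least $k$ edges of $B_{N(0)+1}$ have conductance in $(0,1/s)$. Condition on the type of every edge: closed, in $[1/K,K]$, or neither. This determines $N(0)$ and $\cC$. The conductances remain independent, and each lies in $(0,1/s)$ with probability at most $C\,\P[0<\omega_e<1/s]$. A union bound and Lemma~\ref{geom} give
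$$
\Eb[N(0)^{4d};\,w<1/s]\le C\,\P[0<\omega_e<1/s]^k.
$$
So \eqref{bottle} has mean at most $Ch(t)$. As $|1-m|\le\Eb[\eta_\lambda]$, all the upper bounds follow.

For the lower bound, let $s>K$. If $k=2d$, require all edges at $0$ to have conductance less than $1/s$. If $k=1$, require one given edge at $0$ to have conductance in $(0,1/s)$, the others to be closed, and the other endpoint of that edge to be joined to infinity off $0$. In both cases $0\in\cC\setminus\cB$, and the walk stays at $0$ until time $s$ with probability at least $e^{-2d}$. Hence $\Pb[T>s]\ge c\,\P[0<\omega_e<1/s]^k$, and we integrate in $s$.

Finally, by stationarity, we may average the starting point over its hole:
$$
\Pb[T>s]=\Eb\big[\1_{\{0\notin\cB\}}|H|^{-1}\langle1,e^{sL_H}1\rangle_{\ell^2(H)}\big],
$$
where $L_H$ is the generator killed outside $H$. This is a mixture of decreasing exponentials, so the density of $T$ is non-increasing.
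\end{proof}

\section{Concentration of the resolvent}\label{s:conc}

Let $G_\lambda(x,y)$ be the kernel of $(\lambda-L)^{-1}$ on $\ell^2(\Z^d)$. We often use the inequality
\begin{equation}\label{sector}
\big|\lambda\|f\|_{\ell^2}^2+\cE(f)\big|\ge c\,\big(|\lambda|\,\|f\|_{\ell^2}^2+\cE(f)\big)\qquad(\lambda\in\Sigma).
\end{equation}

\begin{lem}\label{apriori}
For $\lambda\in\Sigma$ and $p<\infty$, one has $\|G_\lambda(0,x)\|_p\le C_p|\lambda|^{-1}e^{-c_p|x|/R}$.
\end{lem}

\begin{proof}
We use the Combes--Thomas argument. Let $\mathsf d(x)$ be the least number of edges of conductance at most $K$ on a lattice path from $0$ to $x$. Counting self-avoiding paths gives
$$
\P[\mathsf d(x)\le|x|/2]\le\sum_{n\ge|x|}(4d)^n\,\P[\omega_e>K]^{n/2}\le2^{1-|x|}.
$$
Let $\psi=\kappa\,(\mathsf d\wedge n)$ with $0<\kappa\le1$, and let $f=e^\psi G_\lambda(0,\cdot)$. Testing the equation against $e^\psi\bar f$ gives $\lambda\|f\|_{\ell^2}^2+\cE(e^{-\psi}f,e^\psi\bar f)=\bar f(0)$, where $\cE(\cdot,\cdot)$ is bilinear. The function $\psi$ varies by at most $\kappa$ across an edge, and does not vary if the conductance exceeds $K$. Hence
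$$
|\cE(e^{-\psi}f,e^\psi\bar f)-\cE(f)|\le C\kappa\|f\|_{\ell^2}\cE(f)^{1/2}+C\kappa^2\|f\|_{\ell^2}^2 .
$$
For $\kappa=c/R$ with $c$ small, \eqref{sector} gives $\|f\|_{\ell^2}\le C/|\lambda|$. Letting $n\to\infty$, we get $|G_\lambda(0,x)|\le C|\lambda|^{-1}e^{-c\,\mathsf d(x)/R}$, which implies the lemma.
\end{proof}

The analytic extensions announced in Section~\ref{s:structure} are
$$
U=G_\lambda e_\theta,\qquad g=\Eb[P_0U(0)],\qquad m=\Eb[P_\lambda1(0)],\qquad W=\Eb[P_\lambda U(0)].
$$
Their behaviour at infinity and \eqref{crude} follow from the bounds on $G_\lambda$ just proved, from \eqref{eta} and Lemma~\ref{geom}, and from $G_\lambda1=1/\lambda$. We also have $U(x)\prec R^{d+2}$, and
\begin{equation}\label{eqU}
LU=\lambda U-e_\theta,\qquad U=G^\circ_\lambda e_\theta+P_\lambda U,\qquad U(x;\omega)=e_\theta(x)\,U(0;\tau_x\omega).
\end{equation}
From now on, $|\lambda|\le1$. Let $b=\E[\tilde U(0)]$, so that $\E[\tilde U(x)]=b\,e_\theta(x)$.

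\begin{lem}\label{bbound}
One has $|b|\prec R^2$ and $|\theta b|\prec R$.
\end{lem}

\begin{proof}
By \eqref{sector}, the function $U_n=G_\lambda(e_\theta\1_{B_n})$ satisfies $R^{-2}\|U_n\|^2_{\ell^2}+\cE(U_n)\le CR^2|B_n|$. By Lemma~\ref{apriori}, $\|U_n(x)-U(x)\|_2\to0$ as $n\to\infty$, uniformly over $x\in B_{n/2}$. Dividing by $|B_n|$ and using stationarity, we obtain, for every edge $e$,
$$
R^{-2}\,\E|U(0)|^2+\E\big[(\omega_e\wedge1)|\nabla U(e)|^2\big]\le CR^2 .
$$
The event $\{N(0)\le R^\eps\}$ is overwhelming. On it, $|\tilde U(0)|\le\sum_{B_{R^\eps}}|U|$, which gives the first bound. In the same way, \eqref{ext} shows that $|b|\,|e_\theta(y)-1|\le\E|\tilde U(y)-\tilde U(0)|\prec R$ for every $y\sim0$. This gives the second bound.
\end{proof}

The main estimate concerns the averages $F_r=|B_r|^{-1}\sum_{x\in B_r}\tilde U(x)$.

\begin{prop}\label{conc}
Uniformly over $1\le r\le R$, one has $F_r-\E[F_r]\prec R\,r^{1-d/2}$. In particular, $\tilde U(0)-b\prec R$.
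\end{prop}

\begin{proof}
Suppose that
\begin{equation}\label{hyp}
\tilde U(0)-b\prec M,\qquad\text{where }M=R^\beta\text{ and }\beta>1.
\end{equation}
This holds for $\beta=d+2$. Put $\rho=\min(M/R,R^{1/(2d+1)})$. We will show that
\begin{equation}\label{gain}
F_r-\E[F_r]\prec M\rho^{-\alpha}r^{1-d/2}.
\end{equation}
For $r=1$, this replaces $\beta$ by $\beta-\alpha\min(\beta-1,\frac1{2d+1})$ in \eqref{hyp}. Finitely many iterations bring $\beta$ as close to $1$ as we wish, and then \eqref{gain} gives the proposition.

\smallskip
\emph{Step 1: local bounds on $U$.} By \eqref{hyp} and Lemma~\ref{bbound}, $U\prec R^2+M$ on $\cB$. This extends to the holes by \eqref{eqU}, \eqref{eta} and the bound $\|G_\lambda^\circ\|_{\ell^2\to\ell^2}\le CR^2$. So, at every site,
\begin{equation}\label{bulk}
|\lambda U|+|LU|\prec1+MR^{-2}.
\end{equation}
On $\cB\cap B_{2\rho}$, we have $U-b\prec M+R\rho\le2M$. Moreover, $\rho^{2d}(1+MR^{-2})\le2M/\rho$. Apply Lemma~\ref{holder} to $U-b$, with inner radius $R^\eps$ and $\eps$ arbitrarily small. For any random radius $\ell\prec1$, we get
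\begin{equation}\label{grad}
\osc_{\cB^+\cap B_\ell(x)}U\prec M\rho^{-\alpha}
\end{equation}
for $x=0$, and then for every $x$ by \eqref{eqU}.

\smallskip
\emph{Step 2: the dual solution.} Let $\nu=|B_r|^{-1}\sum_{x\in B_r}\delta_{[x]}$, so that $F_r=\nu(U)$. Let $v=G_\lambda\nu$ and $S=\cE(v)+R^{-2}\|v\|_{\ell^2}^2$. By \eqref{sector}, $S\le C|\nu(v)|$, and $\nu(v)$ is the average of $\tilde v$ over $B_r$. Compare the averages over $B_r,B_{2r},B_{4r},\dots,B_R$ using the Poincar\'e inequality of $\Z^d$. This gives
$$
|\nu(v)|\le Cr^{1-d/2}\log(2R)\,\|\nabla\tilde v\|_{\ell^2(B_R)}+CR^{-d/2}\|\tilde v\|_{\ell^2(B_R)}.
$$
By \eqref{ext}, the right side is at most $(\max_{B_R}N)^C\log(2R)\,r^{1-d/2}S^{1/2}$. Therefore
\begin{equation}\label{dual}
\cE(v)+R^{-2}\|v\|_{\ell^2}^2\prec r^{2-d}.
\end{equation}

\smallskip
\emph{Step 3: resampling one edge.} Let $\omega'$ be obtained from $\omega$ by resampling the edge $e$, and denote the corresponding objects with a prime. The resolvent identity gives
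\begin{equation}\label{rank}
\nu(U'-U)=-(\omega'_e-\omega_e)\,\nabla U'(e)\,\nabla v(e).
\end{equation}
We have no control on $\omega_e$ or $\omega_e'$, so we move this expression to the backbone.

Let $H$ consist of the endpoints of $e$, and of the sites that can be reached from them by open paths that do not enter $\cB\cap\cB'$. Let $\ell$ bound $N$ and $N'$ within distance $C\ell$ of $e$ and on $B_r$. We claim that $H$ contains $\cB\triangle\cB'$ and lies within distance $3\ell$ of $e$.

Indeed, let $x\in\cB\setminus\cB'$. An infinite open path of regular sites from $x$ must visit an endpoint of $e$, and it stays outside $\cB'$ until then. So $x\in H$, and $x$ is within distance $\ell$ of $e$, by property (b) for $\omega'$. The case $x\in\cB'\setminus\cB$ is symmetric. Beyond distance $\ell$ from $e$, a path that avoids $\cB\cap\cB'$ stays in a hole of $\omega$. This proves the claim.

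If no open edge leaves $H$, then $F_r'=F_r$. Otherwise, every open edge $\{y,z\}$ with $y\in H$ and $z\notin H$ has $z\in\cB\cap\cB'$, and so has conductance in $[1/K,K]$. Fix one such endpoint $z_0$, and put $f=U'-U'(z_0)$ and $\varphi=v-v(z_0)$. Summation by parts in $H$ gives
$$
\sum_H(f\,Lv-\varphi\,L'U')=(\omega_e'-\omega_e)\nabla U'(e)\nabla v(e)+I,
$$
where
$$
I=\sum_{y\in H,\,z\notin H}\omega_{yz}\big(f(y)\varphi(z)-\varphi(y)f(z)\big).
$$
We have $Lv=\lambda v-\nu$ and $(\nu'-\nu)(U')=(\nu'-\nu)(f)$. Together with \eqref{rank}, this gives
\begin{equation}\label{wronsk}
F_r'-F_r=(\nu'-\nu\1_{H^c})(f)+\sum_H(\varphi\,L'U'-\lambda f\,v)+I .
\end{equation}

Let $V_e$ be the box of radius $C\ell$ around $e$, and put
$$
M_1=\osc_{(\cB')^+\cap V_e}U',\qquad M_2=\max_{V_e}\big(|\lambda U'|+|L'U'|\big).
$$
A point $x\in B_r$ contributes to $\nu'-\nu\1_{H^c}$ only if $[x]$ or $[x]'$ lies in $H$. This measure is thus supported in $\cB'\cap V_e$, and has total variation at most $2|B_r\cap V_e|/|B_r|$. At the sites that occur in $I$, we have $|f|\le M_1$, and $|\varphi|\le\ell^C\cE_{V_e}(v)^{1/2}$ by \eqref{ext}. Hence
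\begin{equation}\label{sens}
|F'_r-F_r|^2\le\ell^C\Big(M_1^2\,\big(r^{-2d}\1_{\{V_e\cap B_r\ne\emptyset\}}+\cE_{V_e}(v)\big)+M_2^2\sum_{V_e}|v|^2\Big).
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Write $F_r^e$ for $F_r'$. The moment form of the Efron--Stein inequality \cite[Theorem~2]{bblm} states that, for $p\ge2$,
$$
\|F_r-\E F_r\|_p\le C_p\Big\|\Big(\sum_e|F_r^e-F_r|^2\Big)^{1/2}\Big\|_p .
$$
It extends to countably many variables by martingale convergence.

Suppose first that $e$ is at distance $n\ge R^2$ from $0$. Outside an event of probability $Ce^{-c\sqrt n}$, we can take $\ell=\sqrt n$. For $R$ large, the first term of \eqref{wronsk} then vanishes, and the others are bounded by $n^C\max_{V_e}(1+|U'|)\max_{V_e}|v|$. By Lemma~\ref{apriori}, $\|F_r^e-F_r\|_p$ decays faster than any power of $n$. These edges are negligible.

There are $O(R^{2d})$ other edges, and each resampled environment has law $\P$. So we can use a single $\ell\prec1$ for all of them, and the maxima over $e$ of $M_1$ and $M_2$ obey the bounds \eqref{grad} and \eqref{bulk}. Summing \eqref{sens} and using \eqref{dual}, we get
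$$
F_r-\E F_r\prec r^{1-d/2}\big(M\rho^{-\alpha}+R+M/R\big).
$$
Since $R+M/R\le2M/\rho$, this is \eqref{gain}.
\end{proof}

By Proposition~\ref{conc} and Lemma~\ref{bbound}, $U-b\prec R$ on $\cB\cap B_{N(0)+1}$. This set supports $P_\lambda(0,\cdot)$, so $g-b\prec R$. Using also \eqref{bulk}, we record that
\begin{equation}\label{summary}
g-b\prec R,\qquad\max_{\cB\cap B_{N(0)+1}}|U-g|\prec R,\qquad LU(x)\prec1,\qquad g\prec R^2 .
\end{equation}

\section{Doubling the scale: a proof of Proposition~\ref{mean}}\label{s:mean}

Let $\mu=\lambda m(\lambda)$ and, for $R$ large, $q=g/m$. In this section, a prime indicates that $\lambda$ is replaced by $\lambda'$, with the same $\theta$. We first show that $q$, seen as a function of $\mu$, almost satisfies the scalar resolvent identity.

\begin{lem}\label{approx}
Let $\lambda>0$ be small, and let $\lambda'\in\Sigma$ satisfy $\lambda/4\le|\lambda'|\le\lambda$. Then
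\begin{equation}\label{ident}
q'-q=(\mu-\mu')\,q\,q'+E,\qquad\text{where }E\prec\gamma(R).
\end{equation}
Moreover, $W-mg\prec\gamma(R)$ for all $\lambda\in\Sigma$ with $|\lambda|\le1$.
\end{lem}

\begin{proof}
For functions with the covariance property in \eqref{eqU}, put $(f_1,f_2)=\Eb[\overline{f_1(0)}f_2(0)]$. The kernels $G_\lambda$ and $G^\circ_\lambda$ are symmetric, and vanish between distinct clusters. By stationarity, their adjoints for this product are $G_{\bar\lambda}$ and $G^\circ_{\bar\lambda}$. All the sums involved converge absolutely, by Lemmas~\ref{geom} and~\ref{apriori}. Let $U^\circ=G_\lambda^\circ e_\theta$ and $V=P_\lambda U=U-U^\circ$. The resolvent identities, including \eqref{resP}, give
\begin{align*}
(\lambda-\lambda')(U,U')&=(e_\theta,U')-(U,e_\theta),\\
(\lambda-\lambda')(U^\circ,U^{\circ\prime})&=(e_\theta,U^{\circ\prime})-(U^\circ,e_\theta),\\
(\lambda-\lambda')(U^\circ,V')&=(e_\theta,V'-P_\lambda U'),\\
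(\lambda-\lambda')(V,U^{\circ\prime})&=(P_{\bar\lambda'}U-V,e_\theta).
\end{align*}
Subtracting the last three lines from the first, we obtain the exact identity
\begin{equation}\label{exact}
\Eb[P_\lambda U'(0)]-\Eb[P_{\lambda'}\overline U(0)]=(\lambda-\lambda')\,\Eb\big[P_\lambda\overline U(0)\;P_{\lambda'}U'(0)\big].
\end{equation}
Let $\pi=P_\lambda1(0)$, so that $\Eb[\pi]=m$ and $|\pi-1|\le\eta_\lambda$. For $\theta=0$ we have $U=1/\lambda$, and \eqref{exact} becomes $(\lambda-\lambda')\Eb[\pi\pi']=\mu-\mu'$.

Let $Y=P_0U(0)-g$, which is centred under $\Pb$, and let $\eta=\eta_\lambda+\eta_{\lambda'}$. By \eqref{summary}, $Y\prec R$ and
$$
P_\lambda U(0)=g\,\pi+Y+\eta\,O_\prec(R).
$$
The three other combinations of $\lambda$ and $\lambda'$ have the same form. By \eqref{eta}, $\Eb[\eta\,|Z|]\prec h(R^2)$ whenever $Z\prec1$. Taking expectations, we get $W-mg\prec Rh(R^2)\le2\gamma(R)$. This argument applies to complex $\lambda$ as well.

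For $\lambda>0$, the number $g$ is real, by the symmetry $x\mapsto-x$. So the left side of \eqref{exact} is $mg'-m'g+O_\prec(Rh(R^2))$. On the right side, the terms that are linear in $Y$ or $Y'$ are small because these variables are centred. For instance,
$$
g\,\Eb[\pi Y']=g\,\Eb[(\pi-1)Y']\prec R^3h(R^2).
$$
The expectation on the right is therefore $gg'\,\Eb[\pi\pi']+O_\prec(R^3h(R^2)+R^2)$. Altogether,
$$
mg'-m'g=(\mu-\mu')gg'+O_\prec(1+Rh(R^2)).
$$
Dividing by $mm'$ gives \eqref{ident}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{mean}]
Fix $\eps\in(0,1/20)$. It suffices to prove that $|q-(\mu+a)^{-1}|\le CR^{5\eps}\gamma(R)$. Below, $r$ runs over the large powers of $2$, and an index $r$ means that $\lambda=r^{-2}$.

\smallskip
\emph{Step 1: low frequencies.} The function $\psi_r(\theta)=\mu_rq_r(\theta)$ is the characteristic function under $\Pb$ of the symmetric variable $\Xi_r=\xi\cdot X_{T+r^2\mathbf e}$, where $\mathbf e$ is an independent standard exponential variable. By Lemmas~\ref{geom} and~\ref{apriori}, $\Eb|\Xi_r|^j\le C_j(r\log r)^j$. Hence $\psi_r$ and $\psi_{2r}$ are at least $1/2$ on $I_r=\{|\theta|\le r^{-1-\eps}\}$. Put
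$$
\kappa_r=\frac1{q_r}-\mu_r=\mu_r\Big(\frac1{\psi_r}-1\Big),\qquad D_r=\kappa_{2r}-\kappa_r.
$$
The function $\kappa_r$ is even and non-negative, and vanishes at $0$. Dividing \eqref{ident} by $qq'$ shows that $|D_r|\le Cr^{-4+\eps}\gamma(r)$ on $I_r$. The moment bounds show that $|D_r^{(n)}|\le C_nr^{n-1}$ on $I_r$, for every $n$. Choose $n\ge3/\eps$ in the elementary interpolation inequality
$$
|I_r|^j\sup_{I_r}|D_r^{(j)}|\le C_n\Big(\sup_{I_r}|D_r|+|I_r|^n\sup_{I_r}|D_r^{(n)}|\Big)\qquad(j\le n).
$$
We find that, on $I_r$,
$$
|D_r''|\le Cr^{-2+3\eps}\gamma(r),\qquad|D_r^{(4)}|\le Cr^{5\eps}\gamma(r).
$$
Sum the first bound over the scales above $r$, using that $\gamma(r)/r$ is non-increasing. This shows that $\kappa_r''(0)/2$ has a limit $\bar a$, with error $O(r^{-2+3\eps}\gamma(r))$. Sum the second bound over the scales below $r$, using that the intervals are nested. This gives $|\kappa_r^{(4)}|\le Cr^{5\eps}\gamma(r)$ on $I_r$. By Taylor's formula, $|\kappa_r(\theta)-\bar a\theta^2|\le Cr^{-4+\eps}\gamma(r)$ on $I_r$.

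For the moment, write $a=\bar a\theta^2$ and $y=q-(\mu+a)^{-1}$. We have shown that
\begin{equation}\label{low}
|y_r|\le Cr^\eps\gamma(r)\qquad(\theta\in I_r).
\end{equation}
Since $\kappa_r''(0)=\mu_r\Eb[\Xi_r^2]$, the invariance principle and Fatou's lemma give $\bar a\ge\sigma^2/2>0$. In particular, \eqref{gstar} holds with this value of $a$.

\smallskip
\emph{Step 2: propagation.} The function $(\mu+a)^{-1}$ satisfies \eqref{ident} with $E=0$. Subtract the two identities, and put $Z=(\mu+a)^2y$. This gives
\begin{equation}\label{rec}
Z'\,\Big(1-\frac{\mu+a}{\mu'+a}\,(\mu-\mu')\,y\Big)=Z+(\mu+a)(\mu'+a)\,E .
\end{equation}
By \eqref{gstar}, the bracket is $1+O(R^{-2}|y|)$.

Let $0<|\theta|\le\theta_0$, and let $r_0$ be the largest power of $2$ with $\theta\in I_{r_0}$. It is as large as we wish if $\theta_0$ is small. For $r\ge r_0$, we have $c\theta^2\le\mu_r+a\le C\theta^2r_0^{2\eps}$. Suppose that $|y_s|\le s^{3/2}$ for all powers of $2$ with $r_0\le s<r$. The brackets in \eqref{rec} are then $1+O(s^{-1/2})$, and all their partial products lie in $[1/2,2]$. Iterating \eqref{rec} from \eqref{low} gives $|Z_r|\le C\theta^4r_0^{4\eps}r^\eps\gamma(r)$. Hence
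\begin{equation}\label{high}
|y_r|\le Cr^{5\eps}\gamma(r),
\end{equation}
with $C$ independent of $r_0$. For $r_0$ large, this is at most $r^{3/2}$, and the induction continues. Together with \eqref{low}, this proves \eqref{high} for all large $r$ and all $|\theta|\le\theta_0$.

For a small $\lambda'\in\Sigma$, choose $r$ with $r^{-2}/4\le|\lambda'|\le r^{-2}$, and apply \eqref{rec} once more. This gives the same bound for $y'$.

It remains to identify $\bar a$. By \eqref{high}, $\psi_r(1/r)\to(1+\bar a)^{-1}$. By the invariance principle, the limit is $(1+\sigma^2/2)^{-1}$. So $\bar a=\sigma^2/2$.
\end{proof}

\section{The corrector: a proof of Proposition~\ref{fluct}}\label{s:corr}

Let $0\in\cC$. By Dynkin's formula in the hole of $0$ and \eqref{summary},
\begin{equation}\label{dynkin}
|U(0)-P_0U(0)|\le\EEo_0[T]\max_{B_{N(0)}}|LU|=\EEo_0[T]\;O_\prec(1).
\end{equation}
Since $P_0U(0)-g\prec R$, this proves Proposition~\ref{fluct} for $d=2$. For $d\ge3$, we gain a power of $R$ from the factor $r^{1-d/2}$ in Proposition~\ref{conc}.

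\begin{proof}[Proof of Proposition~\ref{fluct} for $d\ge3$]
Let $\delta=\alpha/(16d)$, $\rho=R^{1/(4d)}$ and $r=\sqrt\rho$. Apply Proposition~\ref{mean} with $\eps=\delta$. Together with \eqref{summary}, it shows that $b$, $g$ and $g^*$ differ by $O_\prec(R^{1+\delta})$. Moreover, $|g^*|\theta^2\rho^2\le CR$. By Proposition~\ref{conc} and a Taylor expansion of $e_\theta$,
\begin{equation}\label{affine}
U(x)=g+i\theta g^*\,\xi\cdot x+O_\prec(R^{1+\delta})\qquad(x\in\cB\cap B_{2\rho}).
\end{equation}

For a large power $n$ of $2$, define
$$
u_n=\frac{U-g}{i\theta g^*}\quad\text{evaluated at }(\lambda,\theta)=(n^{-2},n^{-1}),\qquad\chi_n=P_0u_n(0).
$$
The denominator has modulus of order $n$, and $\Eb[\chi_n]=0$. Now take a general pair $(\lambda,\theta)$ and $n\in[R/2,R]$, and set
$$
w=U-g-i\theta g^*u_n .
$$
Note that $|\theta g^*|\le CR$. In $w$, the linear terms of \eqref{affine} cancel, so $w\prec R^{1+\delta}$ on $\cB\cap B_{2\rho}$. Also, $Lw\prec1$ by \eqref{summary}. Lemma~\ref{holder} gives
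$$
\osc_{\cB\cap B_{2r}}w\prec R^{1+\delta}(r/\rho)^\alpha+\rho^{2d}\le2R^{1-\delta}.
$$
By Proposition~\ref{conc}, the average of $\tilde w$ over $B_r$ differs from a deterministic number by $O_\prec(Rr^{-1/2})$, and $r^{-1/2}\le R^{-\delta}$. Hence $P_0w(0)$ equals this number up to $O_\prec(R^{1-\delta})$. But $P_0w(0)$ is centred under $\Pb$, so $P_0w(0)\prec R^{1-\delta}$. In other words,
\begin{equation}\label{exp}
P_0U(0)=g+i\theta g^*\chi_n+O_\prec(R^{1-\delta}).
\end{equation}

Taking $(\lambda,\theta)=((2n)^{-2},(2n)^{-1})$ in \eqref{exp}, we find $\chi_{2n}-\chi_n\prec n^{-\delta}$. So $\chi_n$ converges to some $\chi$, almost surely and in every $L^p$, and $\chi_n-\chi\prec n^{-\delta}$. We may therefore replace $\chi_n$ by $\chi$ in \eqref{exp}, and \eqref{dynkin} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{corr}]
Let $(\lambda,\theta)=(n^{-2},n^{-1})$, and let $n\to\infty$ along the powers of $2$. By Proposition~\ref{mean}, $g/g^*\to1$. By \eqref{eqU}, almost surely, for every $x\in\cC$,
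$$
P_0u_n(x)=e_\theta(x)\,\chi_n(\tau_x\omega)+\frac g{g^*}\,\frac{e_\theta(x)-1}{i\theta}\longrightarrow\chi(\tau_x\omega)+\xi\cdot x .
$$
Since $Lu_n\prec1/n$, almost surely $Lu_n\to0$ at every site. The holes are finite, so $u_n-P_0u_n\to0$ on $\cC$, as in \eqref{dynkin}. Thus $u_n$ converges pointwise on $\cC$ to the function above, which is therefore harmonic.
\end{proof}

\appendix
\section{Decay of oscillations}\label{s:osc}

The next lemma is a weak form of the elliptic Harnack inequality of \cite{abdh}. For completeness, we give a direct proof by the method of Moser \cite{mos}.

\begin{lem}\label{osc}
There is $c>0$ such that the following holds outside an event whose probability decays faster than any power of $r$. If $u$ is real and harmonic on $\cC\cap B_{5r}$, then
$$
\osc_{\cC\cap B_r}u\le(1-c)\osc_{\cC\cap B_{5r}}u.
$$
\end{lem}

\begin{proof}
Let $p=p(d)$ be large. We may assume that $r$ is large, and we work on the event
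\begin{equation}\label{goodN}
\max_{B_{5r}}N\le r^{1/4},\qquad\sum_{B_{5r}}N^p\le Cr^d .
\end{equation}
To estimate its probability, let $n=\lfloor r^{1/(4p)}\rfloor$. In the definition of $N$, replace $\cB$ by the set of sites joined to distance $n$ by an open path of regular sites, and truncate the result at $n$. By Lemma~\ref{geom}, the new field agrees with $N$ on $B_{5r}$ outside an event of probability $Cr^de^{-cn}$, and its $p$-th moment is bounded. It has range of dependence $Cn$, and its $p$-th power is at most $r^{1/4}$. Split $B_{5r}$ into $(Cn)^d$ families of independent variables and apply Hoeffding's inequality. This shows that \eqref{goodN} has the required probability.

Extend functions on $\cC$ by $0$, and write $\|f\|_{q,s}=(r^{-d}\sum_{B_s}|f|^q)^{1/q}$. For each $y$, the sum of $N(x)^{-d-1}$ over the $x$ with $y\in B_{4N(x)}(x)$ is bounded by a constant. By \eqref{goodN} and H\"older's inequality, it follows that, for $s\le4r$,
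\begin{equation}\label{trick}
|f_1(x)|^q\le CN(x)^d\!\!\sum_{B_{4N(x)}(x)}\!\!|f_2|^q\ \text{ on }B_s\quad\Longrightarrow\quad\|f_1\|_{q',s}\le C\|f_2\|_{q,s+\sqrt r},
\end{equation}
for each of the finitely many pairs $q'<q$ used below. Fix $2<q_1<q_2<q_3=2+1/d$, and define $q_0\in(1,2)$ by $1/q_0=1/q_3+1/d$.

Let $f\ge0$ be subharmonic on $\cC\cap B_{4r}$, let $s\in[r,2r]$, and let $\med f$ be the smallest median of $\tilde f$ on $B_r$. The maximum principle in the holes and \eqref{trick} give $\|f\|_{q_2,s}\le C\|\tilde f\|_{q_3,s+\sqrt r}$. By the Sobolev--Poincar\'e inequality in a box of $\Z^d$, this is at most $Cr\|\nabla\tilde f\|_{q_0,s+\sqrt r}+C\med f$. By \eqref{ext} and \eqref{trick},
\begin{equation}\label{sob}
\|f\|_{q_2,s}\le C\big(r^{2-d}\,\cE_{B_{s+2\sqrt r}}(f)\big)^{1/2}+C\med f .
\end{equation}
Also, $\med f\le C\|\tilde f\|_{1,r}\le C\|f\|_{q_1,r+\sqrt r}$, by \eqref{trick}.

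Let $s+3\sqrt r\le s'\le3r$. Take a standard cutoff function and make it constant on each hole. We obtain $\psi$, equal to $1$ on $B_{s+2\sqrt r}$ and to $0$ outside $B_{s'-1}$. Edges of conductance larger than $K$ lie inside holes, so
$$
\omega_{xy}(\psi(x)-\psi(y))^2\le C\,(N(x)\wedge N(y))^2/(s'-s)^2.
$$
Since $f$ is subharmonic, $\cE(\psi f)\le\sum_{\{x,y\}}\omega_{xy}f(x)f(y)(\psi(x)-\psi(y))^2$. With \eqref{goodN} and \eqref{sob}, this gives
$$
\|f\|_{q_2,s}\le\frac{Cr}{s'-s}\,\|f\|_{q_1,s'} .
$$
Apply this inequality to the powers $f^{(q_2/q_1)^{j-1}}$, for $1\le j\le\log r$. Start from the radius $2r$, and decrease it by $r/(2j^2)$ at step $j$. The last exponent exceeds $\log r$, so the last norm controls the maximum. We get
\begin{equation}\label{locbd}
\max_{B_r}f\le C\|f\|_{q_1,2r}.
\end{equation}

Now normalize $u$ so that $0\le u\le1$ on $\cC\cap B_{5r}$. Replacing $u$ by $1-u$ if needed, assume that $\tilde u\ge1/2$ on at least half of $B_r$. For $\eps>0$, let $v=2u+\eps$ and $f=\max(0,-\log v)$. Then $f$ is subharmonic and $\med f=0$. Take the cutoff $\psi$ with $s=2r$ and $s'=3r$. Testing $Lv=0$ against $\psi^2/v$ on $\cC$ gives
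$$
\sum_{\{x,y\}\subset\cC}\omega_{xy}\,v(x)v(y)\Big(\frac{\psi(x)}{v(x)}-\frac{\psi(y)}{v(y)}\Big)^2\le\cE(\psi)\le Cr^{d-2}.
$$
Since $(\log v_1-\log v_2)^2\le(v_1-v_2)^2/(v_1v_2)$, we deduce that $\cE_{B_{2r+2\sqrt r}}(f)\le Cr^{d-2}$. By \eqref{sob} and \eqref{locbd}, $f\le C$ on $B_r$. Letting $\eps\to0$, we obtain $u\ge c$ on $\cC\cap B_r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abdh} S.~Andres, M.T.~Barlow, J.-D.~Deuschel, B.M.~Hambly. Invariance principle for the random conductance model. \emph{Probab. Theory Related Fields} 156 (2013).

\bibitem{an} S.~Andres, S.~Neukamm. Berry--Esseen theorem and quantitative homogenization for the random conductance model with degenerate conductances. \emph{Stoch. PDE Anal. Comput.} 7 (2019).

\bibitem{ap} P.~Antal, A.~Pisztora. On the chemical distance for supercritical Bernoulli percolation. \emph{Ann. Probab.} 24 (1996).

\bibitem{adh} T.~Arbogast, J.~Douglas, U.~Hornung. Derivation of the double porosity model of single phase flow via homogenization theory. \emph{SIAM J. Math. Anal.} 21 (1990).

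\bibitem{ad} S.~Armstrong, P.~Dario. Elliptic regularity and quantitative homogenization on percolation clusters. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{akm} S.~Armstrong, T.~Kuusi, J.-C.~Mourrat. \emph{Quantitative stochastic homogenization and large-scale regularity}. Springer (2019).

\bibitem{bbhk} N.~Berger, M.~Biskup, C.~Hoffman, G.~Kozma. Anomalous heat-kernel decay for random walk among bounded random conductances. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 44 (2008).

\bibitem{bp} M.~Biskup, T.M.~Prescott. Functional CLT for random walk among bounded random conductances. \emph{Electron. J. Probab.} 12 (2007).

\bibitem{bblm} S.~Boucheron, O.~Bousquet, G.~Lugosi, P.~Massart. Moment inequalities for functions of independent random variables. \emph{Ann. Probab.} 33 (2005).

\bibitem{cn} J.G.~Conlon, A.~Naddaf. Green's functions for elliptic and parabolic equations with random coefficients. \emph{New York J. Math.} 6 (2000).

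\bibitem{da} P.~Dario. Optimal corrector estimates on percolation cluster. \emph{Ann. Appl. Probab.} 31 (2021).

\bibitem{dg} P.~Dario, C.~Gu. Quantitative homogenization of the parabolic and elliptic Green's functions on percolation clusters. \emph{Ann. Probab.} 49 (2021).

\bibitem{fm} L.R.G.~Fontes, P.~Mathieu. On symmetric random walks with random conductances on $\Z^d$. \emph{Probab. Theory Related Fields} 134 (2006).

\bibitem{gno} A.~Gloria, S.~Neukamm, F.~Otto. Quantification of ergodicity in stochastic homogenization: optimal bounds via spectral gap on Glauber dynamics. \emph{Invent. Math.} 199 (2015).

\bibitem{go} A.~Gloria, F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39 (2011).

\bibitem{gq} A.~Gloria, S.~Qi. Moment bounds on correctors for the degenerate random conductance model. arXiv:2605.20115 (2026).

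\bibitem{gri} G.~Grimmett. \emph{Percolation}, second edition. Springer (1999).

\bibitem{kv} C.~Kipnis, S.R.S.~Varadhan. Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. \emph{Comm. Math. Phys.} 104 (1986).

\bibitem{lss} T.M.~Liggett, R.H.~Schonmann, A.M.~Stacey. Domination by product measures. \emph{Ann. Probab.} 25 (1997).

\bibitem{mat} P.~Mathieu. Quenched invariance principles for random walks with random conductances. \emph{J. Stat. Phys.} 130 (2008).

\bibitem{mos} J.~Moser. A new proof of De Giorgi's theorem concerning the regularity problem for elliptic differential equations. \emph{Comm. Pure Appl. Math.} 13 (1960).

\bibitem{mo12} J.-C.~Mourrat. A quantitative central limit theorem for the random walk among random conductances. \emph{Electron. J. Probab.} 17 (2012).

\bibitem{mo14} J.-C.~Mourrat. Kantorovich distance in the martingale CLT and quantitative homogenization of parabolic equations with random coefficients. \emph{Probab. Theory Related Fields} 160 (2014).

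\bibitem{pp} M.D.~Penrose, A.~Pisztora. Large deviations for discrete and continuous percolation. \emph{Adv. in Appl. Probab.} 28 (1996).

\bibitem{pet} V.V.~Petrov. \emph{Sums of independent random variables}. Springer (1975).

\bibitem{tim} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013).

\end{thebibliography}

\end{document}
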